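\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\hm{\mathfrak{m}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}

\title{Naked singularities for the Einstein--Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{35Q75, 35Q20, 83C75, 35B44}
\keywords{Einstein--Boltzmann system, relativistic kinetic theory, cosmic censorship, implosion}

\begin{abstract}
We show that a self-gravitating relativistic gas of hard balls, massive or massless, can form a naked singularity. The initial data are smooth, spherically symmetric local J\"uttner equilibria of compact support and arbitrarily small mass. The density and the Ricci curvature blow up at the centre in finite proper time, no trapped sphere ever forms, and future null infinity is incomplete. The proof rests on an imploding flow along which the Knudsen number tends to zero while gravity stays weak.
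\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the formation of singularities in a relativistic gas that obeys the Boltzmann equation and moves under its own gravity. We show that smooth initial data of arbitrarily small mass can produce a curvature singularity that is not hidden in a black hole.

A gas can be described either as a fluid or through its distribution function. Fluid models break down easily, since they form shocks and implosions even without gravity. Kinetic models are thought to be safer, because the dispersion of velocities opposes concentration. For this reason kinetic matter is a standard testing ground for the weak cosmic censorship conjecture, according to which the singularities of gravitational collapse are generically invisible from far away \cite{And,Chr99}. To our knowledge, no naked singularity arising from smooth data was known for either the Einstein--Vlasov or the Einstein--Boltzmann system.

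In Minkowski space the relativistic Boltzmann equation has global renormalized solutions \cite{DE} and global smooth solutions near equilibrium \cite{GS}. Its hydrodynamic limit is the relativistic Euler system, as long as the latter stays regular \cite{SS}. For Marle's BGK model with constant collision frequency, Calvo, Jabin and Soler \cite{CJS} constructed global weak solutions with large data. The relaxation rate of that model does not grow with the density, so that small scales are essentially collisionless. Binary collisions behave in the opposite way, and this is what we exploit.

With gravity, local solutions of the Einstein--Boltzmann system were obtained in \cite{BCB} under abstract assumptions on the cross section; see also \cite{LR}. For collisionless matter in spherical symmetry, small data disperse \cite{RR} and a first singularity outside the trapped region can only occur at the centre \cite{DR}. Naked singularities have been constructed for dust \cite{Chr84}, for a scalar field \cite{Chr94} and in vacuum \cite{RSR}, in the last two cases from data of limited regularity. Guo, Had\v zi\'c and Jang \cite{GHJ} constructed them for perfect fluids with small sound speed.

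The works closest to ours in method concern Newtonian gases. Starting from the smooth Euler implosions of \cite{MRRS,BCG,SWWZ}, Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} proved blow-up for the Landau equation with very hard potentials. Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} did so for the cut-off Boltzmann equation, again with very hard potentials. These interactions lie outside the physical range, in which the known Newtonian implosions do not lead to kinetic blow-up \cite{GHS}.

Our starting point is the following count. Let a hot relativistic gas implode at time $t=0$, with temperature $|t|^{-\beta}$ in a region of size $|t|$. Its particle density is of order $|t|^{-3\beta}$ and its energy density of order $|t|^{-4\beta}$. For a constant cross section this gives
\[
\text{Knudsen number}\sim |t|^{3\beta-1},\qquad \frac{\text{mass}}{\text{radius}}\sim |t|^{2-4\beta}.
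\]
If $1/3<\beta<1/2$, collisions keep the gas in local equilibrium, while gravity is too weak to trap light.

There are several obstacles to turning this into a proof. The relativistic implosions of Shao, Wei and Zhang \cite{SWZ} correspond, for radiation, to $\beta<1/4$, so other profiles are needed. The collision frequency of hard balls is bounded, and cannot absorb the growth at large momenta caused by temperature gradients. The gravitational force requires control of momentum derivatives. Finally, a black hole could still form around the implosion, in a region where we have no estimates on the distribution function.

Section \ref{sec:2} introduces the system and states the result. Section \ref{sec:3} constructs the imploding flow and Section \ref{sec:4} studies the collision operator. In Sections \ref{sec:5} and \ref{sec:6} we solve the Einstein--Boltzmann system in a cone with vertex at the singular point. Section \ref{sec:7} deals with the exterior of this cone.

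\section{Preliminaries and statement of the problem}\label{sec:2}

\subsection{General conventions}
The speed of light and Newton's constant are equal to one, and the signature is $(-,+,+,+)$. Particles have mass $m\ge0$. Their momenta $p\in\R^3$ are measured in an orthonormal frame, and we put $p^0=\sqrt{m^2+|p|^2}$ and $\hat p=p/p^0$. If $m=0$ the point $p=0$ is removed. Repeated indices are summed, and $A\lesssim B$ means $A\le CB$.

\subsection{The collision operator}
Hard balls have a constant differential cross section \cite{CK}. Its value plays no role, and we normalize it so that $Q(f,g)=Q^+(f,g)-f\nu_g$ with
\begin{align*}
Q^+(f,g)(p)&=\frac1{p^0}\int \mathsf s\,f(p')g(q')\,\delta^{(4)}(p^\mu+q^\mu-p'^\mu-q'^\mu)\frac{dq}{q^0}\frac{dp'}{p'^0}\frac{dq'}{q'^0},\\
\nu_g(p)&=4\pi\int\big(|\hat p-\hat q|^2-|\hat p\times\hat q|^2\big)^{1/2}g(q)\,dq .
\end{align*}
Here $\mathsf s=-(p+q)^\mu(p+q)_\mu\le4\min(p^0q^0,p'^0q'^0)$. The operator $Q^+$ is symmetric, and
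\begin{equation}\label{L1}
\int Q^+(f,g)\,dp=\int f\nu_g\,dp,\qquad |\nu_g|\le8\pi\|g\|_{L^1}.
\end{equation}
Let $\Psi$ be the span of $1,p^0,p^1,p^2,p^3$. Then $\int\psi\,Q(f,f)\,dp=0$ for $\psi\in\Psi$. Moreover $Q(J,J)=0$ for every J\"uttner equilibrium $J=n\exp(u^\mu p_\mu/T)$, where $n\ge0$, $T>0$ and $u^\mu$ is a future unit timelike vector.

Let $X$ be one of the six generators of the Lorentz group, that is, a boost $K_i=p^0\partial_{p^i}$ or a rotation. Since $p^0Q$ is Lorentz invariant,
\begin{equation}\label{leibniz}
XQ(f,g)=Q(Xf,g)+Q(f,Xg)-\frac{Xp^0}{p^0}\,Q(f,g),
\end{equation}
and the same holds for the gain and loss terms separately. Both $Xp^0/p^0$ and $X\hat p$ are polynomials in $\hat p$, hence bounded.

\subsection{The Einstein--Boltzmann system}
We call $f(t,x,p)$ spherically symmetric if it is invariant under the simultaneous action of $O(3)$ on $x$ and $p$. With $r=|x|$, we write the metric as
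\[
g=-e^{2\phi}dt^2+e^{2\lambda}dr^2+r^2d\mathbb S^2,\qquad \phi(t,0)=0,
\]
so that $t$ is the proper time at the centre. The tensor $T^{\mu\nu}=\int p^\mu p^\nu f\,dp/p^0$ has components $\rho=T^{00}$, $j=(T^{0i})$ and $P=(T^{il})$. In the variables of Rein and Rendall \cite{RR} the system reads
\begin{gather}
\partial_tf+e^{\phi-\lambda}\hat p\cdot\nabla_xf-\big(e^{\phi-\lambda}\nabla\phi-4\pi e^{\phi+\lambda}(j\cdot\hat p)\,x\big)\cdot Kf=e^\phi Q(f,f),\label{EB}\\
\hm=4\pi r^3\!\int_0^1\!\rho(t,\theta x)\theta^2d\theta,\quad e^{-2\lambda}=1-\frac{2\hm}r,\quad \nabla\phi=e^{2\lambda}\Big(\frac{\hm}{r^3}x+4\pi Px\Big).\label{metric}
\end{gather}
The function $\hm$ is the Hawking mass.

Equations \eqref{metric} are the $tt$ and $rr$ components of Einstein's equations, and the other components follow. Indeed, integrating \eqref{EB} against $p^0$ and using \eqref{metric} gives $\partial_t\rho+\nabla\cdot(e^{\phi-\lambda}j)=0$. Hence $\partial_t\lambda=-4\pi e^{\phi+\lambda}x\cdot j$, which is the $tr$ component. It shows that the left-hand side of \eqref{EB} is the geodesic transport operator. Therefore $T^{\mu\nu}$ is divergence free, and the Bianchi identity yields the angular components.

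\begin{Definition}
A \emph{development} of an initial datum is a smooth, spherically symmetric solution of the Einstein--Boltzmann system with $f\ge0$, whose past boundary is the initial slice and for which this slice is a Cauchy surface. It need not be covered by the coordinates $(t,x)$.
\end{Definition}

\subsection{Main result and comments on the proof}

\begin{Theorem}\label{main}
Let $m\ge0$. There are $\beta\in(2/5,3/7)$, $R>1$ and $C>0$ with the following property. For every $t_0<0$ close enough to zero there is a smooth, spherically symmetric local J\"uttner equilibrium $f^0$, supported in $|x|\le2R|t_0|$ and of ADM mass at most $C|t_0|^{3-4\beta}$, and there is a development $\cM_0$ of $f^0$ from time $t_0$, such that:
\begin{enumerate}
\item $\cM_0$ contains the cone $\cC=\{t_0\le t<0,\ |x|<R|t|\}$. In $\cC$,
\[
C^{-1}\le|t|^{4\beta}\rho\le C,\qquad C^{-1}\le|t|^{8\beta}R_{\mu\nu}R^{\mu\nu}\le C .
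\]
\item In every development $\cM$ that contains $\cM_0$ we have $2\hm/r\le C|t_0|^{2-4\beta}<1$. In particular $\cM$ has no trapped or marginally trapped sphere of symmetry.
\item Every such $\cM$ has an incomplete future null infinity. More precisely, the outgoing null cone of the sphere $\{t=t_0,\ r=3R|t_0|\}$ is complete and lies in a Schwarzschild region. All ingoing radial null geodesics that start on it, normalized so that $r$ initially decreases at unit rate, have affine length at most $3R|t_0|$ in $\cM$.
\end{enumerate}
\end{Theorem}

The last two points apply to all extensions of $\cM_0$, and so to a maximal one. Point (3) is the definition of a naked singularity used in \cite{Chr99,RSR}.

\begin{Remark}
The data are tuned through finitely many parameters, so the theorem does not contradict the generic form of cosmic censorship. The singularity is milder than a self-similar one, since $2\hm/r\to0$ at the vertex of $\cC$. We do not prove that the solution stays smooth outside $\cC$ up to the outgoing light cone of the vertex. Points (2) and (3) hold whether or not a second singularity forms there.
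\end{Remark}

Inside $\cC$ we compare $f$ with the J\"uttner equilibrium of an imploding radiation flow. As in \cite{BCGJVY,JSWZZ}, the difference is split into a macroscopic and a microscopic part. Collisions damp the latter. The former solves the linearized Euler equations up to a small source, and its finitely many unstable modes are removed by a topological argument, as in \cite{MRRS}. Large momenta are handled by a weight with an exponential core and a small polynomial tail. This is a one-norm version of the splittings in \cite{Caf,GMM}. Outside $\cC$ we use nothing but the monotonicity of the Hawking mass and Raychaudhuri's equation, in the manner of \cite{Chr99,Daf}.

\section{An imploding radiation flow}\label{sec:3}

For $m=0$, the equilibrium $\exp(u^\mu p_\mu/T)$ has particle current $8\pi T^3u^\mu$ and energy--momentum tensor $8\pi T^4(4u^\mu u^\nu+g^{\mu\nu})$. For a radial flow of velocity $\tanh\zeta$ in Minkowski space, both are conserved if
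\begin{equation}\label{euler}
\partial_t(T^3\cosh\zeta)+r^{-2}\partial_r(r^2T^3\sinh\zeta)=0,\qquad \partial_t(T\sinh\zeta)+\partial_r(T\cosh\zeta)=0 .
\end{equation}
This section is devoted to the following result.

\begin{Proposition}\label{profile}
There are $\beta\in(2/5,3/7)$, $R>1$ and analytic functions $\Theta>0$ and $|v|<1$ on $[-R,R]$ such that
\[
T=|t|^{-\beta}\Theta(z),\qquad \tanh\zeta=v(z),\qquad z=r/|t|,
\]
solves \eqref{euler} for $t<0$. The function $\Theta$ is even, $v$ is odd and $v'(0)=-\beta$. Moreover $\theta=\operatorname{artanh}z+\zeta$ is increasing on $[0,1)$, with $\theta'>0$.
\end{Proposition}

\subsection{Reduction to an Abel equation}
The ansatz turns \eqref{euler} into
\[
3(z+v)\frac{\Theta'}\Theta+(1+zv)\zeta'+3\beta+\frac{2v}z=0,\qquad (1+zv)\frac{\Theta'}\Theta+(z+v)\zeta'+\beta v=0 .
\]
The second equation determines $\Theta$ up to a factor. Eliminating it we find
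\begin{equation}\label{odez}
\big((1+zv)^2-3(z+v)^2\big)\zeta'=-3\beta(1-v^2)-2v(1+zv)/z .
\end{equation}
Near $z=0$ this has an odd analytic solution with $v'(0)=-\beta$, which depends continuously on $\beta$ (see also \cite{SWZ}). We call it the central solution.

Put $z=\tanh\eta$, $\theta=\eta+\zeta$ and $c=3(1-\beta)/2$. Then \eqref{odez} becomes
\begin{equation}\label{odeeta}
(1-2\sinh^2\theta)\,\theta_\eta=2(c-\coth\eta\,\sinh\theta\cosh\theta).
\end{equation}
In this section we write
\[
x=\tfrac12-\sinh^2\theta,\qquad q=\sinh^2\theta\cosh^2\theta=\tfrac34-2x+x^2,\qquad Y=c\,(c-\sqrt q\,\coth\eta).
\]
Thus $cx\theta_\eta=Y$, and $Y$, as a function of $x$, satisfies
\begin{equation}\label{abel}
\cE[Y]:=Y-G-c^{-2}\big(qYY'+(1-\tfrac x2)Y^2\big)=0,\qquad G=\tfrac d2x+x^2-\tfrac12x^3,
\end{equation}
where $d=c^2-3/4$. We take $d>0$ small. Then $\beta$ is close to $1-1/\sqrt3$, which lies in $(2/5,3/7)$.

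The polynomial $G$ vanishes at some $x_S=-d/2+O(d^2)$. It is negative on $(x_S,0)$ and positive on $(-\infty,x_S)\cup(0,1/2]$. We shall use repeatedly that
\begin{equation}\label{nozero}
(Y^2)'\to-2c^2G/q\qquad\text{wherever }Y\to0 .
\end{equation}

The sonic point $(x,Y)=(0,0)$ is a node. Its slopes are the roots $a=d/2+O(d^2)$ and $a_+=1+O(d)$ of $a=d/2+3a^2/(4c^2)$. The ratio $\omega=a_+/a=4c^2/(3a)-1$ increases to infinity as $d\downarrow0$. If $\omega$ is not an integer, the Briot--Bouquet theorem, applied to $Y/x$, gives a unique analytic solution $\sum_{j\ge1}y_jx^j$ with $y_1=a$. Let $P_j$ be its Taylor polynomial of degree $j$. For $j\ge2$,
\begin{equation}\label{rec}
\cE[P_{j-1}]=-f_jx^j+O(x^{j+1}),\qquad y_j=\frac{\omega+1}{\omega-j}\,f_j,
\end{equation}
where the first identity defines $f_j$.

We fix a large odd integer $n$ and let $\omega\in(n,n+1)$. Shooting between consecutive integers goes back to \cite{MRRS,BCG,SWZ}. The signs that it requires will come here from a maximum principle.

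\subsection{The separatrix}
The point $(x_S,0)$ is a saddle, and its two analytic invariant curves have slopes of opposite signs. Let $Y^S$ be the one with negative slope. This slope is $O(d)$.

\begin{Lemma}\label{sep}
If $n$ is large, $Y^S$ is defined on $[x_S,0)$ and satisfies $P_n<Y^S<0$ on $(x_S,0)$. Moreover $f_n\ge1$ and $f_{n+1}\ge1$.
\end{Lemma}

\begin{proof}
Write $Y=Y^S$. By \eqref{nozero} it stays negative on $(x_S,0)$. It also stays above the line $d\cdot x$, on which $\cE<0$. Hence $Y=O(d^2)$ and $Y(0^-)=0$.

Let $Y_j$, $G_j$ and $\Sigma_j$ be the Taylor coefficients of $Y$, $G$ and $Y^2$ at the point $x$. Differentiating \eqref{abel} we get, for $j\ge1$,
\[
Y_j=G_j+\frac1{2c^2}\Big(q(j+1)\Sigma_{j+1}-\big((2-2x)j-2+x\big)\Sigma_j+(j-2)\Sigma_{j-1}\Big).
\]
Set $\varpi=-qY/c^2$. This function is $O(d^2)$, vanishes at $x_S$ and is positive on $(x_S,0)$. For $j=1$ we find $\varpi Y_1'+Y_1=O(d+Y_1^2)$, and so $Y_1=O(d)$ on the whole interval. For $j\ge2$ we use $(j+1)Y_{j+1}=Y_j'$ to obtain
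\begin{equation}\label{Yj}
\varpi Y_j'+\alpha_jY_j=F_j,\qquad \alpha_j=1-(j+1)qY_1/c^2+O(jd|x|).
\end{equation}
With $S_j=\sum_{i=2}^{j-2}Y_iY_{j-i}$, the right-hand side is
\[
F_j=G_j+\frac{j+1}2S_{j+1}-\frac{4(j-1)}3S_j+\frac{2(j-2)}3S_{j-1}+O(jd)\big(|Y_{j-1}|+|Y_{j-2}|\big),
\]
up to factors $1+O(d)$ in front of the three sums. All these $O$-terms are uniform in $j$.

For fixed $j$ we have $\alpha_j=1+O(d)$, and \eqref{Yj} keeps $Y_j$ between the infimum and the supremum of $F_j/\alpha_j$. Computing recursively, we find that up to errors $O(d)$
\[
(Y_2,\dots,Y_7)=\big(1,\ \tfrac32,\ \tfrac72,\ \tfrac{55}4,\ \tfrac{238}3,\ \tfrac{1151}2\big).
\]

We claim that $Y_j\ge\frac72Y_{j-1}$ for every $j\ge5$. This is true for $j\le7$. Let $j\ge8$ and assume it for the smaller indices. Raising the larger index in each product of $S_j$ shows that $S_{j+1}\ge\frac72S_j$. Also $S_{j+1}\ge2Y_2Y_{j-1}$. Therefore
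\begin{equation}\label{Fj}
F_j\ge\Big(\frac{5j+37}{21}-Cjd\Big)Y_{j-1}.
\end{equation}
Since $Y_{j-1}'=jY_j$, the function $D=Y_j-\frac72Y_{j-1}$ satisfies
\[
\varpi D'+\big(\alpha_j+\tfrac72j\varpi\big)D\ge\Big(\frac{5j+37}{21}-\frac72-Cjd\Big)Y_{j-1}\ge\Big(\frac1{48}-Cd\Big)jY_{j-1}>0 .
\]
At $x_S$ we have $\varpi=0$ and $\alpha_j>0$, so $D(x_S)>0$. At a first zero of $D$ we would have $D'>0$, which is absurd. The claim follows.

All derivatives of $Y$ of order at least two are thus positive. The slope $Y_1$ has a limit at $0^-$, which is $O(d)$ and hence equals $a$. Consequently $\alpha_j(0^-)=(\omega-j)/(\omega+1)$. For $2\le j\le n$ this is positive, and \eqref{Yj} gives $Y_j\le F_j/\alpha_j$ near zero. By induction $Y_j$ has a finite limit. Since $\varpi=O(|x|)$ and $Y_j'$ is integrable, $\varpi Y_j'\to0$ along a sequence, so the limit is $y_j$. Now \eqref{Fj} gives $f_n,f_{n+1}\ge1$. Finally $Y>P_n$ by Taylor's formula, because $n+1$ is even and $Y_{n+1}>0$.
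\end{proof}

\subsection{Crossing the sonic point}

\begin{Lemma}\label{match}
For some $\omega\in(n,n+1)$ the central solution reaches the sonic point and coincides near it with the analytic solution.
\end{Lemma}

\begin{proof}
The central solution starts at $x=1/2$ with $Y=c^2/3<1/3$. For $d=0$ and $0<x\le1/2$,
\[
x^{-1}\cE[\tfrac23x]=\tfrac29-\tfrac{11}{27}\big(x-\tfrac12x^2\big)\ge\tfrac5{72}.
\]
So for small $d$ the line $2x/3$ is a barrier as $x$ decreases. Together with \eqref{nozero} this gives $0<Y<2x/3$ on $(0,1/2)$. The wedge excludes the slope $a_+$. Hence $Y=ax+O(x^2)$, uniformly for $\omega\in[n,n+1]$.

Let $j=n$ or $j=n+1$, and $D=Y-P_{j-1}$. By \eqref{abel} and \eqref{rec},
\[
D'=\Big(\frac\omega x+O(1)\Big)D-(\omega+1)f_jx^{j-1}\big(1+O(x)\big).
\]
With an integrating factor $I=1+O(x)$ this becomes
\begin{equation}\label{intf}
(x^{-\omega}ID)'=-(\omega+1)f_jx^{j-1-\omega}\big(1+O(x)\big).
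\end{equation}
We integrate from a small fixed $x_0>0$. Taking $j=n+1$, we see that $\Gamma(\omega)=\lim_{x\downarrow0}x^{-\omega}(Y-P_n)$ exists and is continuous on $(n,n+1)$.

For $\omega\ge n+\frac12$ the coefficients of $P_n$ are bounded, and
\[
\Gamma(\omega)=\frac{(\omega+1)f_{n+1}x_0^{n+1-\omega}}{n+1-\omega}+O(1).
\]
For $\omega\le n+\frac12$ we use \eqref{intf} with $j=n$. The divergent part of the integral is $y_nx^{n-\omega}$, and what remains is
\[
\Gamma(\omega)=-\frac{(\omega+1)f_nx_0^{n-\omega}}{\omega-n}+O(1).
\]
By Lemma \ref{sep}, $\Gamma$ tends to $-\infty$ and $+\infty$ at the two ends of the interval, so it has a zero. For that $\omega$, the difference between $Y$ and the analytic solution is $o(x^\omega)$ and solves $D'=(\omega/x+O(1))D$. Hence it vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}]
We continue the solution of Lemma \ref{match} to $x<0$. By \eqref{rec} and Lemma \ref{sep} we have $y_{n+1}<0$, so $Y<P_n<Y^S$ for small $x<0$. By uniqueness $Y$ stays below $Y^S$ and does not tend to the saddle. It cannot blow up, because $(Y^2)'=O(1+Y^2)$ locally. By \eqref{nozero} it stays negative for $x\le x_S$. Thus $Y/x$ is analytic and positive on $(-\infty,1/2)$.

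Equation \eqref{abel} says that $\xi=(c-Y/c)/\sqrt q$ solves $\xi'=(\xi^2-1)cx/(2\sqrt q\,Y)$. Hence $\xi>1$ everywhere, and $\xi=\coth\eta$ defines a solution of \eqref{odeeta} with $\theta_\eta=Y/(cx)>0$. As $x\to-\infty$ we have $\theta\to\infty$, and \eqref{odeeta} gives $\theta_\eta=1+O(e^{-2\eta}+e^{-2\theta})$. So $\eta\to\infty$ and $\zeta=\theta-\eta$ has a finite limit. At $z=1$ the coefficient of $\zeta'$ in \eqref{odez} is $-2(1+v)^2\neq0$. The solution therefore extends analytically to some $[0,R]$ with $R>1$, on which $1+zv>0$.
\end{proof}

\section{Collision estimates}\label{sec:4}

In this section momenta are called $k$ and the particle mass is $\mu\in[0,1]$. The four-velocity $u$ and the temperature $\Theta$ range over the compact set of values taken by the profile. For $0<\delta\le1$ and $\ell\ge10$ we define
\[
E=-u^\nu k_\nu/\Theta,\qquad J=e^{-E},\qquad \tau=(1+E)^{-\ell},\qquad W=J+\delta\tau .
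\]
Let $(\cdot,\cdot)_W$ and $|\cdot|_W$ be the scalar product and norm of $L^2(dk/W)$. We put
\[
Lg=Q(J,g)+Q(g,J),\qquad \cN=\Big\{g:\int\psi g\,dk=0\text{ for all }\psi\in\Psi\Big\}.
\]
The space $\cN$ is the orthogonal complement of $W\Psi$, and it does not depend on $u$, $\Theta$ or $\delta$. We aim at the following statement.

\begin{Proposition}\label{coll}
There are $\ell\ge10$ and $c>0$ such that, uniformly for small $\mu$ and $\delta$,
\begin{gather}
|Q^+(f,g)|_W+|f\nu_g|_W\lesssim|f|_W|g|_W,\label{bil}\\
(Lg,g)_W\le-c|g|_W^2\qquad\text{for }g\in\cN.\label{coer}
\end{gather}
\end{Proposition}

We first compute the kernel of $Q^+$. Put $\Delta=k'-k\in\R^3$ and $\Delta^0=k'^0-k^0$, so that $q=q'+\Delta$. If $\varphi$ is the azimuth of $q'$ around $\Delta$, then $dq'=q^0q'^0|\Delta|^{-1}dq^0dq'^0d\varphi$. Hence
\begin{equation}\label{kernel}
Q^+(f,g)(k)=\int\frac{f(k')}{k^0k'^0|\Delta|}\iint\mathsf s\,g(q')\,dq'^0d\varphi\,dk' .
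\end{equation}
In the inner integral $q^0=q'^0+\Delta^0$ and $\big||q|-|q'|\big|\le|\Delta|\le|q|+|q'|$. In particular $2q'^0\ge|\Delta|-\Delta^0$.

The statements of the next two lemmas are preserved, up to constants, by bounded boosts and dilations. We prove them for $E=k^0$.

\begin{Lemma}\label{point}
We have $Q^+(W,W)\lesssim W$. There are $C$, independent of $\ell$, and $E_0=E_0(\ell)$ such that $Q^+(W,J^{3/2})\le C\ell^{-1}W$ for $E>E_0$. Finally, $Q^+(W\mathbf 1_{E>E_1},J^{3/2})\to0$ uniformly as $E_1\to\infty$.
\end{Lemma}

\begin{proof}
Let $f,g\ge0$ be functions of the energy. In \eqref{kernel} we write $dk'=2\pi k'^0|\Delta||k|^{-1}dk'^0d|\Delta|$. For fixed $e_1=k'^0$ and $e_2=q'^0$, the variable $|\Delta|$ lies in an interval of length at most $2\min(|k|,e_2)$. The two bounds on $\mathsf s$ then give
\begin{align}
Q^+(f,g)&\le C\iint f(e_1)g(e_2)(e_1+e_2)\,de_1de_2,\label{p1}\\
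Q^+(f,g)&\le\frac C{E^2}\iint_{e_1+e_2\ge E}f(e_1)g(e_2)\,e_1e_2^2\,de_1de_2\qquad(E\ge2).\label{p2}
\end{align}
The first bound proves the last assertion, and also the first assertion for $E\le2$. By symmetry we may assume $e_1\ge E/2$ when $f=g=\tau$, so \eqref{p2} gives $Q^+(\tau,\tau)\lesssim\tau$. Since $J\lesssim\tau$ and $Q^+(J,J)=\nu_JJ$, the first assertion follows.

Next, \eqref{p2} gives $Q^+(J,J^{3/2})\le CJ/E$, and
\[
Q^+(\tau,J^{3/2})\le\frac C{(\ell-2)E^2}\int_0^\infty e_2^2e^{-3e_2/2}\big(1+(E-e_2)_+\big)^{2-\ell}de_2 .
\]
By dominated convergence this is at most $C\tau/\ell$ for large $E$.
\end{proof}

We write $L=-\nu_J+\cK$, with $\cK g=2Q^+(g,J)-J\nu_g$. The next lemma is classical for a fixed mass; see \cite{GS} for $\mu>0$ and \cite{STV} for $\mu=0$. We need it uniformly.

\begin{Lemma}\label{gap}
There is $c_0>0$ such that, for small $\mu$, we have $\nu_J\ge c_0$ and $-(Lg,g)_J\ge c_0\inf_{\psi\in\Psi}|g-J\psi|_J^2$.
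\end{Lemma}

\begin{proof}
The square root in $\nu_J$ is at least $|\hat q|-\hat k\cdot q/|q|$, whose angular mean is $|\hat q|$. This proves the first bound.

Conjugate $L$ by $J^{1/2}$, so that it acts on $L^2(dk)$. By \eqref{kernel} and $\mathsf s\le4k'^0q'^0$, the kernel of the gain term is bounded by
\[
\frac{C(1+|\Delta|)e^{-|\Delta|/2}}{k^0|\Delta|}.
\]
This is square integrable for $|k|\le A$, and for $|k|>A$ it defines an operator of norm $O(1/A)$. The kernel of $J\nu_g$ is bounded by $Ce^{-(|k|+|k'|)/2}$. The kernels converge almost everywhere as $\mu\to0$. Hence $\cK$ converges in norm to its value at $\mu=0$, which is compact.

Suppose the lemma fails. Then there are $\mu_i\to0$ and unit vectors $g_i$, orthogonal to $J^{1/2}\Psi$, with $Lg_i\to0$; here we use that $L$ is bounded, symmetric and nonpositive. Since $g_i=\nu_J^{-1}\cK g_i+o(1)$, a subsequence converges strongly. The limit is $J^{1/2}\psi\ne0$, it is orthogonal to $J^{1/2}\Psi$, and $\psi(k)+\psi(q)$ depends only on the sum of the null vectors $k^\nu$ and $q^\nu$.

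It remains to see that such a $\psi$ belongs to $\Psi$. Averaging over Lorentz transformations and dilations close to the identity, we may assume it smooth. Nearly collinear collisions show that $\psi$ is affine on each ray. So $\psi=\psi_0+\psi_1$ with $\psi_i$ homogeneous of degree $i$, and each part has the same property as $\psi$. On the sector spanned by two null vectors, $\psi_0(k)+\psi_0(q)$ is a constant function of $k^\nu+q^\nu$, and $\psi_1(k)+\psi_1(q)$ is a linear one. Therefore $\psi_0$ is constant and $\psi_1$ is linear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coll}]
By the Cauchy--Schwarz inequality,
\begin{align*}
|Q^+(f,g)|^2&\le Q^+(W,W)\,Q^+(f^2/W,g^2/W),\\
|Q^+(g,J)|^2&\le Q^+(W\mathbf 1_{g\ne0},J^{3/2})\,Q^+(g^2/W,J^{1/2}).
\end{align*}
The first line, \eqref{L1} and Lemma \ref{point} give \eqref{bil}. The second line gives, after increasing $E_0$,
\[
|\mathbf 1_{E>E_0}\cK g|_W\le C\ell^{-1/2}|g|_W ,
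\]
with $C$ independent of $\ell$.

Let $g\in\cN$ with $|g|_W=1$. Split $g=g_<+g_>$ at the level $E=E_1\ge E_0$. By Lemma \ref{point} we can choose $E_1$, independently of $g$ and $\delta$, so that $|\mathbf 1_{E\le E_0}\cK g_>|_W\le\ell^{-1/2}$. We can also arrange that the five moments of $g_>$ are at most $\ell^{-1/2}$; they are the opposites of those of $g_<$. Now
\[
(Lg,g)_W=(Lg_<,g_<)_W-(\nu_Jg_>,g_>)_W+(\cK g_>,g_<)_W+(\cK g,g_>)_W .
\]
The last two terms are at most $C\ell^{-1/2}$. On $\{E\le E_1\}$ we have $W/J\to1$ as $\delta\to0$. By Lemma \ref{gap}, the first term is therefore at most $-c_0|g_<|_W^2+C/\ell+o(1)$. Thus $(Lg,g)_W\le-c_0+C\ell^{-1/2}+o(1)$. We choose $\ell$ large and then $\delta$ small.
\end{proof}

\section{Set-up in similarity variables}\label{sec:5}

\subsection{The rescaled system}
We write $f(t,x,p)=F(s,y,k)$, with
\[
s=-\log|t|,\qquad y=x/|t|,\qquad k=|t|^\beta p ,
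\]
and work in the ball $B=\{|y|<R\}$. The rescaled mass is $\mu=me^{-\beta s}$. The Knudsen number is $\eps=e^{-\kappa s}$, with $\kappa=3\beta-1\in(0,1)$. Equation \eqref{EB} becomes
\begin{equation}\label{res}
\cD F=\eps^{-1}e^\phi Q(F,F),
\end{equation}
where
\[
\cD=\cT+a\,\hat k\cdot\nabla_y+(b_0+b_1\hat k)\cdot K,\qquad \cT=\partial_s-\beta k\cdot\nabla_k+(y+\hat k)\cdot\nabla_y .
\]
The operator $\partial_s-\beta k\cdot\nabla_k$ is the derivative at fixed $p$. It commutes with the Lorentz generators and preserves $\cN$.

Let $\gamma=e^{-(2-4\beta)s}$, and let $\rho,j,P$ now denote the moments of $F$. With $\bar\rho(y)=\int_0^1\rho(\theta y)\theta^2d\theta$, the coefficients are given by
\begin{gather*}
e^{-2\lambda}=1-8\pi\gamma|y|^2\bar\rho,\qquad \nabla_y\phi=4\pi\gamma e^{2\lambda}(\bar\rho y+Py),\qquad \phi(s,0)=0,\\
a=e^{\phi-\lambda}-1,\qquad b_0=-e^{\phi-\lambda}\nabla_y\phi,\qquad b_1=4\pi\gamma e^{\phi+\lambda}y\otimes j .
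\end{gather*}
Since $\beta<3/7$, we have
\[
\gamma\le\eps,\qquad \mu\lesssim\eps .
\]

From now on $E$, $J$ and $W$ are those of Section \ref{sec:4}, with temperature $\Theta(|y|)$, velocity $v(|y|)y/|y|$ and $\delta=\eps^2$. The letter $Z$ stands for a derivative $\partial_{y_i}$ or a Lorentz generator, and $Z^I$ for a word of length $|I|$ in these fields. We set
\[
\|g\|^2=\int_B|g|_W^2\,dy,\qquad \|g\|_j^2=\sum_{|I|\le j}\|Z^Ig\|^2 .
\]
On bounded intervals of $s$, the weight $W$ is equivalent to $(1+|k|)^{-\ell}$.

We write $O_*(A)$ for a quantity bounded by $Cs^CA$. Since $E^jJ\lesssim(\log\delta^{-1})^jW$, we have
\begin{equation}\label{logW}
Z^IW=O_*(W),\qquad \cT W=O_*(W).
\end{equation}
The Sobolev inequality for $g/\sqrt W$ then gives $\sup_y|g|_W=O_*(\|g\|_2)$. Hence, by \eqref{leibniz} and \eqref{bil},
\begin{equation}\label{tame}
\|Q(g,g)\|_j=O_*\big(\|g\|_{j-2}\|g\|_j\big)\qquad(j\ge8).
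\end{equation}

The map $\rho\mapsto\bar\rho$ is bounded on $H^j(B)$, because $\theta^{2-3/2}$ is integrable. So for $j\ge2$ the coefficients $\phi,a,b_0,b_1\in H^j(B)$ are locally Lipschitz functions of $F$ for the norm $\|\cdot\|_j$, as long as $2\hm/r<1$. For large $s$,
\begin{equation}\label{grav}
\|F\|_j\lesssim1\quad\Longrightarrow\quad\|(\lambda,\phi,a,b_0,b_1)\|_{H^j(B)}\lesssim\gamma\le\eps .
\end{equation}

If $|a|<R-1$, all characteristics of $\cD$ leave $B$ through its boundary. Then, for any smooth $\chi(y)>0$,
\begin{equation}\label{energy}
\frac12\frac d{ds}\int_B\chi|g|_W^2\le\int_B\chi\,(\cD g,g)_W+\frac12\iint\frac{\chi g^2}W\Big(\cD\log\frac\chi W+\operatorname{div}\cD\Big).
\end{equation}
The divergence in $(y,k)$ is $3-3\beta+O(\gamma)$.

\begin{Lemma}\label{local}
Let $N\ge8$. Let $F(s_0)\ge0$ be spherically symmetric, with all norms $\|F(s_0)\|_j$ finite, $\sup2\hm/r<1$ and $\sup|a|<R-1$. Then \eqref{res} has a unique local solution with the same properties. It can be continued while $\|F\|_N$ stays bounded and the two inequalities hold with a margin. It depends continuously on smooth families of data. The same is true in any larger ball.
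\end{Lemma}

\begin{proof}
Given $F^i$, we compute $\cD^i$ and $\phi^i$ from it and solve
\[
\cD^iF^{i+1}+\eps^{-1}e^{\phi^i}\nu_{F^i}F^{i+1}=\eps^{-1}e^{\phi^i}Q^+(F^i,F^i)
\]
along characteristics. No boundary condition is needed, and the sign and the symmetry are preserved.

The commutator $[Z^I,\cD^i]$ is a sum of words of length at most $|I|$. Their coefficients are polynomials in $\hat k$, possibly multiplied by derivatives of $a,b_0,b_1$. Apply \eqref{energy} with the weight $(1+|k|)^{-\ell}$ and use \eqref{leibniz} and \eqref{bil}. In each product, put the factor with fewer derivatives in $L^\infty_y$. This shows that, on a short interval, the iterates are bounded in $\|\cdot\|_N$ and contract in $\|\cdot\|_{N-1}$. The same difference estimate gives uniqueness.

For $j>N$ the estimate of $\|F\|_j$ is linear once $\|F\|_{j-1}$ is known, so smoothness persists. Continuity in $\|\cdot\|_N$ follows by interpolation.
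\end{proof}

\subsection{The linearized Euler operator}
Let $(E,\tilde k)$ be the components of $k^\nu/\Theta$ in the rest frame obtained by the pure boost with velocity $v(|y|)y/|y|$. Let $\psi=(\psi_1,\dots,\psi_5)$ be the constant linear combinations of $(1,E,\tilde k)$ that the Gram--Schmidt process gives in $L^2(e^{-|\tilde k|}d\tilde k)$ when $\mu=0$. They form a basis of $\Psi$ for every $\mu$. For $V:B\to\R^5$ we put $\psi_V=V\cdot\psi$, and we call $V$ radial if $\psi_V$ is spherically symmetric.

Taking $\mu=0$, define
\begin{gather*}
A^\nu=\int J\,\psi\otimes\psi\,k^\nu\frac{dk}{k^0},\qquad \Lambda^i=y_i+(A^0)^{-1}A^i,\\
\mathsf C=(A^0)^{-1}\!\int\psi\otimes\cT(J\psi)\,dk,\qquad \cL=-\Lambda^i\partial_i-\mathsf C .
\end{gather*}
The system $\partial_sV=\cL V$ is symmetric hyperbolic, and $y_iA^0\Lambda^i>0$ on $\partial B$. Extending the coefficients to $\R^3$ and restricting the solutions, we obtain a strongly continuous semigroup $e^{s\cL}$ on each space $H^j_{\rm rad}(B)$.

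Below, $\alpha$ runs over the ordered tuples in $\{1,2,3\}^j$, and $\partial_\alpha$ is the corresponding derivative.

\begin{Lemma}\label{repuls}
There are a smooth radial function $\Phi$ and $c_1>0$ such that, for all $j\ge1$, all radial $V$ and $\chi_j=e^{-2j\Phi}$,
\begin{align*}
\mathcal Q_j(V)&:=\sum_\alpha\int_B\chi_j\,A^0\partial_\alpha V\cdot\big([\partial_\alpha,\Lambda^i]\partial_iV+j\,\partial_i\Phi\,\Lambda^i\partial_\alpha V\big)\\
&\ge c_1j\int_B\chi_j|\nabla^jV|^2-C_j\|V\|_{H^{j-1}}^2 .
\end{align*}
\end{Lemma}

\begin{proof}
Up to terms of lower order, the integrand is $j\chi_j$ times the sum, over the derivatives $V'$ of order $j-1$ of $V$, of
\begin{equation}\label{form}
A^0\partial_lV'\cdot\big((\partial_l\Lambda^i)\partial_iV'+\partial_i\Phi\,\Lambda^i\partial_lV'\big).
\end{equation}
By Lorentz invariance, $(A^\nu)$ is $\Theta^3$ times the boost of a constant four-vector of symmetric matrices $(\mathrm{Id},\Xi^i)$. For a unit vector $e$, the eigenvalues of $e\cdot\Xi$ are $0$ and $\pm1/\sqrt3$.

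Since $v'(0)=-\beta$, we find $\partial_l\Lambda^i(0)=(1-\beta)\delta_{il}+\beta\,\Xi^l\Xi^i$. At $y=0$ the form \eqref{form} is therefore $\Theta^3\big((1-\beta)|\nabla V'|^2+\beta|\Xi^i\partial_iV'|^2\big)$. It remains positive definite for small $|y|$.

Away from the origin, write $y=ze$ with $|e|=1$. As $V$ is radial, $\nabla^jV=e^{\otimes j}\partial_z^jV$ up to terms of lower order. Along the ray, $A^0$ is a positive multiple of $\mathrm{Id}+v\,e\cdot\Xi$, and
\[
e_i\Lambda^i=z+(\mathrm{Id}+v\,e\cdot\Xi)^{-1}(v+e\cdot\Xi).
\]
Both matrices are diagonal in a basis that does not depend on $z$. The eigenvalues of the second are $\sigma=z+\tanh(\zeta+\theta_*)$, with $\tanh\theta_*\in\{0,\pm1/\sqrt3\}$. It thus suffices to arrange $\sigma'+\Phi'\sigma>0$ on $[0,R]$.

For $z<1$ put $w=\tanh(\theta+\theta_*)$, so that $w'>0$ by Proposition \ref{profile}. Then $\sigma=(1-z^2)w/(1-zw)$, and
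\[
\sigma'+\frac{2z}{1-z^2}\,\sigma=(1-z^2)\frac{w'+w^2}{(1-zw)^2}>0 .
\]
On $[1,R]$, and hence slightly to the left of $1$, the function $\sigma$ is bounded below by a positive constant. We take $\Phi'=2z/(1-z^2)$ up to a point close enough to $1$, and continue $\Phi'$ as a smooth nondecreasing function.
\end{proof}

\begin{Lemma}\label{spec}
For $j$ large there are $\vartheta\in(0.7\kappa,0.8\kappa)$, $c>0$ and a projection $\Pi$ of finite rank on $H^j_{\rm rad}(B)$, commuting with $e^{s\cL}$, such that
\[
\|e^{s\cL}(1-\Pi)\|\lesssim e^{-(\vartheta+c)s}.
\]
Moreover, for a suitable scalar product on the range of $\Pi$, we have $(\cL+\vartheta)\xi\cdot\xi\ge c|\xi|^2$.
\end{Lemma}

\begin{proof}
For a smooth radial solution of $\partial_sV=\cL V$,
\[
\frac12\frac d{ds}\sum_\alpha\int\chi_jA^0\partial_\alpha V\cdot\partial_\alpha V\le-\mathcal Q_j(V)+C_0\int\chi_j|\nabla^jV|^2+C_j\|V\|_{H^j}\|V\|_{H^{j-1}},
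\]
with $C_0$ independent of $j$. For large $j$, Lemma \ref{repuls}, interpolation and the $L^2$ energy estimate give
\[
\|e^{s\cL}V\|_{H^j}\le Ce^{-s}\|V\|_{H^j}+Ce^{Cs}\|V\|_{L^2}.
\]
The embedding $H^j(B)\subset L^2(B)$ is compact. By Hennion's theorem \cite{Hen}, such an inequality bounds the essential spectral radius of $e^\cL$ by $e^{-1}$. Hence the spectrum of $\cL$ in $\{\operatorname{Re}\ge-\kappa\}$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup decays faster than $e^{-\kappa s}$ on the complementary invariant subspace \cite[Section V.3]{EN}. We choose $\vartheta$ so that no eigenvalue has real part $-\vartheta$, and let $\Pi$ be the spectral projection for $\{\operatorname{Re}>-\vartheta\}$.
\end{proof}

\section{Energy estimates}\label{sec:6}

We fix $N\ge10$ large and apply Lemma \ref{spec} with $j=N-2$. Constants may depend on $N$ but not on $s_0$, which is chosen last. We decompose
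\[
F=J+w,\qquad w=W\psi_U+h,\qquad h(s,y,\cdot)\in\cN .
\]
Since $\|Z^I(W\psi)\|_{L^2(dk/W)}\lesssim1$, the norm $\|w\|_j$ is equivalent to $\|U\|_{H^j}+\|h\|_j$. The core of the section is the next estimate.

\begin{Proposition}\label{apriori}
Let $s_0$ be large. Let $F$ be a solution on $[s_0,s_1]$ with
\[
\|w(s_0)\|_N\lesssim e^{-\vartheta s_0},\qquad \|h(s_0)\|_N\lesssim\eps(s_0),\qquad |\Pi U(s)|\le3e^{-\vartheta s}\ \text{ on }[s_0,s_1].
\]
Then on $[s_0,s_1]$
\begin{gather}
\|w\|_N\le\eps^{2/5},\qquad \|w\|_{N-2}\le\eps^{2/3},\label{boot}\\
\|\partial_sU-\cL U\|_{H^{N-2}}=O_*(\eps).\label{macro}
\end{gather}
\end{Proposition}

The bounds \eqref{boot} hold strictly at $s_0$. We assume them on a subinterval and improve them there.

\subsection{The equations for the perturbation}
Since $Q(J,J)=0$ and $L(J\psi_U)=0$, equation \eqref{res} reads
\begin{equation}\label{w}
\cD w=\eps^{-1}Lh+S,
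\end{equation}
where
\[
S=-\cD J+\eps^{-1}\big(\delta L(\tau\psi_U)+Q(w,w)+(e^\phi-1)Q(F,F)\big).
\]
We have $\|\delta\tau\psi_U\|_N\lesssim\delta^{1/2}=\eps$. Together with \eqref{tame}, \eqref{grav} and \eqref{boot}, this gives
\begin{equation}\label{S}
\|S\|_N=O_*(1).
\end{equation}
The collision terms have no moments. Also $\int\psi\,\cT J\,dk=0$ when $\mu=0$, by Proposition \ref{profile}. Since $0\le k^0-|k|\le\mu$, we conclude that
\begin{equation}\label{mom}
\Big\|\int\psi\,\cD w\,dk\Big\|_{H^N}=\Big\|\int\psi\,\cD J\,dk\Big\|_{H^N}\lesssim\mu+\gamma\lesssim\eps .
\end{equation}

Let $A^0_s=\int W\psi\otimes\psi\,dk$. For any $V$ and any $g$ with values in $\cN$, we have
\begin{equation}\label{star}
(A^0_s)^{-1}\!\int\psi\,\cD(W\psi_V+g)\,dk=\partial_sV+\Lambda_s^i\partial_iV+\mathsf C_sV+\int(c^i\partial_ig+c^0g)\,dk .
\end{equation}
To see this, note that $(\partial_s-\beta k\cdot\nabla_k+y\cdot\nabla_y)g\in\cN$, and integrate the term with $Kg$ by parts. The matrices $A^0_s,\Lambda^i_s,\mathsf C_s$ differ from $A^0,\Lambda^i,\mathsf C$ by $O(\eps)$ in $H^N(B)$. The coefficients $c^\nu$ are finite sums of functions of $y$, bounded in $H^N(B)$, times functions of $k$ that are $O(1+|k|)$. Taking $(V,g)=(U,h)$ and using \eqref{mom}, we obtain
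\begin{equation}\label{dsU}
\|\partial_sU\|_{H^{N-1}}\lesssim1,\qquad \|\partial_sU-\cL U\|_{H^{N-2}}\lesssim\eps+\|h\|_{N-1}.
\end{equation}

\subsection{The microscopic part}

\begin{Lemma}\label{micro}
If $|I|\le N$ and $Z^I$ contains at most $N-1$ derivatives in $y$, then $\|Z^Ih\|=O_*(\eps)$.
\end{Lemma}

\begin{proof}
We argue by induction on $|I|$. We have $\cD h=\eps^{-1}Lh+S-\cD(W\psi_U)$. At most $N-1$ derivatives fall on $\partial_sU$ and $\nabla U$, so $\|Z^I\cD(W\psi_U)\|\lesssim1$ by \eqref{dsU}. Next, $\|[Z^I,\cD]h\|=O_*(\|h\|_N)=O_*(1)$. By \eqref{leibniz}, \eqref{bil} and the induction hypothesis, $\|[Z^I,L]h\|\lesssim\|h\|_{|I|-1}=O_*(\eps)$. Thus $g=Z^Ih$ satisfies
\[
\|\cD g-\eps^{-1}Lg\|=O_*(1).
\]
If $Z^I$ contains no Lorentz generator, then $g\in\cN$. Otherwise an integration by parts bounds the five moments of $g$ in $L^2(B)$ by $C\|h\|_{|I|-1}$. In both cases Proposition \ref{coll} gives
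\[
\int_B(Lg,g)_W\le-c\|g\|^2+O_*(\eps^2).
\]
We use \eqref{energy} with $\chi=1$. By \eqref{logW} its last term is $O_*(\|g\|^2)$. Hence
\[
\frac d{ds}\|g\|^2\le-\frac c\eps\|g\|^2+O_*(\eps),
\]
and the result follows because $\|g(s_0)\|\lesssim\eps(s_0)$.
\end{proof}

In particular \eqref{dsU} gives \eqref{macro}. Duhamel's formula and Lemma \ref{spec} yield $\|(1-\Pi)U\|_{H^{N-2}}\lesssim e^{-\vartheta s}$. Therefore
\begin{equation}\label{low}
\|w\|_{N-2}\lesssim e^{-\vartheta s}\le\eps^{0.7},
\end{equation}
which improves the second bound in \eqref{boot}.

\subsection{Derivatives of top order}
The remaining derivatives are those of order $N$ in $y$. They have to be estimated for $U$ and $h$ together, or else a derivative is lost.

\begin{Lemma}\label{top}
We have $\|w\|_N^2=O_*(\eps)$.
\end{Lemma}

\begin{proof}
For $\alpha\in\{1,2,3\}^N$ put
\[
w_\alpha=W\psi_{\partial_\alpha U}+\partial_\alpha h,\qquad \mathsf E=\sum_\alpha\int_B\chi_N|w_\alpha|_W^2 .
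\]
Since $\partial_\alpha h\in\cN$, the two parts of $w_\alpha$ are orthogonal. So $\mathsf E$ is equivalent to $\|\nabla^NU\|_{L^2}^2+\|\nabla^Nh\|^2$. We apply \eqref{energy} to $w_\alpha$ and examine three contributions.

\emph{Pairing with $\partial_\alpha h$.} The difference $r_\alpha=\partial_\alpha w-w_\alpha$ involves at most $N-1$ derivatives of $U$. Hence $\|\cD r_\alpha\|\lesssim1$ by \eqref{dsU}. Differentiating \eqref{w} and using \eqref{S} and Lemma \ref{micro}, we find
\[
\|\cD w_\alpha-\eps^{-1}L\partial_\alpha h\|=O_*(1).
\]
By \eqref{coer},
\[
\int\chi_N(\cD w_\alpha,\partial_\alpha h)_W\le-\frac c\eps\|\partial_\alpha h\|^2+O_*(\|h\|_N).
\]

\emph{Pairing with $W\psi_{\partial_\alpha U}$.} This only involves the moments of $\cD w_\alpha$. We write \eqref{star} for $(\partial_\alpha U,\partial_\alpha h)$ and subtract the derivative $\partial_\alpha$ of \eqref{star} for $(U,h)$. The terms of order $N+1$ cancel. By \eqref{mom}, we have in $L^2(B)$
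\[
(A^0_s)^{-1}\!\int\psi\,\cD w_\alpha\,dk=-[\partial_\alpha,\Lambda^i]\partial_iU+O\big(\|U\|_{H^{N-1}}+\|h\|_N+\eps\big).
\]

\emph{The last term of \eqref{energy}.} By \eqref{logW}, the terms that contain $\partial_\alpha h$ are $O_*(\|h\|_N)$. The terms quadratic in $\partial_\alpha U$ are at most
\[
-N\int\chi_N\,\partial_i\Phi\,A^0\partial_\alpha U\cdot\Lambda^i\partial_\alpha U+C_0\int\chi_N|\partial_\alpha U|^2+O_*(\eps).
\]
Here $C_0$ is independent of $N$, because $\int|\psi|^2(W+|\cT W|)\,dk$ is bounded by an absolute constant.

Adding up, we arrive at
\begin{align*}
\frac12\frac{d\mathsf E}{ds}\le{}&-\mathcal Q_N(U)+C_0\int\chi_N|\nabla^NU|^2+C\|U\|_{H^N}\|U\|_{H^{N-1}}\\
&-\frac c\eps\|\nabla^Nh\|^2+O_*(\|h\|_N+\eps).
\end{align*}
By Lemma \ref{micro}, $\|h\|_N\lesssim\|\nabla^Nh\|+O_*(\eps)$. So the second line is at most $-\frac c{2\eps}\|\nabla^Nh\|^2+O_*(\eps)$. For the first line we use Lemma \ref{repuls}, the fact that $N$ is large, and interpolation. This gives
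\[
\frac{d\mathsf E}{ds}\le-\mathsf E+C\|U\|_{L^2}^2+O_*(\eps)\le-\mathsf E+O_*(\eps).
\]
As $\kappa<1$ and $\mathsf E(s_0)\lesssim\eps(s_0)$, we get $\mathsf E=O_*(\eps)$. The other derivatives are covered by Lemma \ref{micro} and interpolation.
\end{proof}

Lemma \ref{top} improves the first bound in \eqref{boot}. By continuity, Proposition \ref{apriori} is proved.

\subsection{Choice of the initial datum}
Smooth functions are dense in $H^{N-2}_{\rm rad}(B)$. So there is a linear map $\xi\mapsto V_\xi$, from the range of $\Pi$ to smooth radial functions on $\overline B$, with $\Pi V_\xi=\xi$. For $|\xi|\le2$ we take
\begin{equation}\label{data}
F(s_0)=J\exp\big(e^{-\vartheta s_0}\psi_{V_\xi}\big).
\end{equation}
This is a smooth local J\"uttner equilibrium. Since $2\vartheta>\kappa$, a Taylor expansion gives
\[
\|w(s_0)-e^{-\vartheta s_0}W\psi_{V_\xi}\|_N\lesssim\eps(s_0).
\]
Thus the initial conditions of Proposition \ref{apriori} hold. Moreover $\mathsf z(s)=e^{\vartheta s}\Pi U(s)$ satisfies $\mathsf z(s_0)=\xi+o(1)$ as $s_0\to\infty$.

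By Lemma \ref{local} and Proposition \ref{apriori}, the solution exists as long as $|\mathsf z|\le3$. During that time $\mathsf z'=(\cL+\vartheta)\mathsf z+o(1)$ by \eqref{macro}. By Lemma \ref{spec}, the derivative of $|\mathsf z|$ is positive when $1\le|\mathsf z|\le3$.

Suppose that for every $\xi$ there is a first time $s(\xi)\ge s_0$ with $|\mathsf z|\ge1$. By transversality, $s(\xi)$ is continuous. The map $\xi\mapsto\mathsf z(s(\xi))$ is then continuous on $\{|\xi|\le2\}$, never vanishes, and is close to the identity on the boundary. This contradicts Brouwer's theorem. Hence, for some $\xi$, the solution is global in $s$ and satisfies \eqref{boot}.

\begin{proof}[Proof of Theorem \ref{main}, point (1)]
Let $t_0=-e^{-s_0}$. We extend the parameters of the equilibrium \eqref{data} smoothly and symmetrically to $|y|\le2R$. We then multiply by a smooth radial cut-off, equal to one on $B$ and supported in $|y|<2R$. This defines $f^0$. Its mass is $O(|t_0|^{3-4\beta})$.

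Lemma \ref{local}, in a larger ball, gives a solution for a short time, which is vacuum outside the causal future of the support. By uniqueness it agrees with the solution just constructed in $\cC$. Let $\cM_0$ be the union of this short-time solution, of $\cC$, and of the Schwarzschild domain of dependence of $\{t=t_0,\ r>2R|t_0|\}$. The lateral boundary of $\cC$ is spacelike, so $\cM_0$ is a development.

By \eqref{boot} and the Sobolev inequality, $|F-J|_W\to0$ uniformly in $B$. Hence, uniformly in $\cC$ as $t\uparrow0$,
\[
|t|^{4\beta}T^{\mu\nu}-8\pi\Theta^4(4u^\mu u^\nu+g^{\mu\nu})\to0 .
\]
This difference is also small at all times, because $s_0$ is large. Since $R_{\mu\nu}R^{\mu\nu}=64\pi^2T_{\mu\nu}T^{\mu\nu}$, point (1) follows.
\end{proof}

\section{The exterior region}\label{sec:7}

It remains to prove points (2) and (3) of Theorem \ref{main}. Let $\cM\supset\cM_0$ be any development. In this section $u$ and $v$ are null coordinates on the quotient of $\cM$ by the rotations, with $g=-\Omega^2du\,dv+r^2d\mathbb S^2$ and $v$ increasing outwards. Einstein's equations give (see for instance \cite{DR})
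\begin{gather}
\partial_u(\Omega^{-2}r_u)=-4\pi r\Omega^{-2}T_{uu},\qquad 1-\frac{2\hm}r=-4\Omega^{-2}r_ur_v,\label{g1}\\
\hm_u=8\pi r^2\Omega^{-2}(T_{uv}r_u-T_{uu}r_v),\qquad r_{uv}=\frac{2\hm/r^2}{1-2\hm/r}\,r_ur_v+4\pi rT_{uv}.\label{g2}
\end{gather}
Since $f\ge0$, we have $T_{uu}\ge0$ and $T_{uv}\ge0$. Nothing else about the matter will be used.

Fix $R_1\in(1,R)$. Let $\Sigma\subset\cM_0$ be the piecewise smooth spacelike curve
\[
t=\max(-r/R_1,\,t_0),\qquad 0<r<\infty .
\]
The part of $\cM$ below $\Sigma$ lies in $\cC$. There $2\hm/r\lesssim\gamma_0:=|t_0|^{2-4\beta}$, by point (1). On $\Sigma$,
\[
\hm\le\bar\hm(r):=C\min(r,|t_0|)^{3-4\beta}.
\]
The function $\bar\hm$ is nondecreasing. Since $\beta<1/2$,
\begin{equation}\label{sub}
\sup_r\frac{\bar\hm(r)}r+\int_0^\infty\frac{\bar\hm(r)}{r^2}\,dr\lesssim\gamma_0 .
\end{equation}

We normalize the coordinates by $u=-r$ and $v=r$ on $\Sigma$. Decomposing the tangent vector of $\Sigma$ along the two null directions, we find
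\[
-r_u=\tfrac12\Big(1-e^{\phi-\lambda}\frac{dt}{dr}\Big)\qquad\text{on }\Sigma .
\]
By \eqref{grav} there is $c>0$, depending only on $R_1$, such that $0<-r_u\le1-c$ on $\Sigma$.

The centre of $\cM$ is a connected timelike curve. Its part in $\cC$ cannot be extended, because the curvature blows up along it. So the whole centre lies below $\Sigma$, and both past-directed radial null rays from a point above $\Sigma$ meet $\Sigma$. Such a point therefore has coordinates $0<-u\le v$. By global hyperbolicity, the compact triangle between its two rays and $\Sigma$ belongs to $\cM$.

\begin{Lemma}\label{ext}
If $\gamma_0$ is small, then everywhere to the future of $\Sigma$
\[
0<-r_u\le1,\qquad r\ge\frac c2\,v,\qquad \frac{2\hm}r\lesssim\gamma_0 .
\]
\end{Lemma}

\begin{proof}
The first equation in \eqref{g1} gives $r_u<0$. We work in one of the triangles above and argue by continuity, assuming that $r\ge cv/4$ and $2\hm/r\le1/2$. Then $r_v>0$ by \eqref{g1}, and $\hm_u\le0$ by \eqref{g2}. Following an ingoing ray back to $\Sigma$, we get
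\[
\hm(u,v)\le\bar\hm(v)\le\bar\hm(4r/c)\lesssim\bar\hm(r).
\]
By \eqref{sub}, $2\hm/r\lesssim\gamma_0$. The second equation in \eqref{g2} now gives
\[
\partial_v\log(-r_u)\le C\,\frac{\bar\hm(r)}{r^2}\,r_v .
\]
Integrating from $\Sigma$ along an outgoing ray and using \eqref{sub}, we obtain
\[
-r_u\le(1-c)e^{C\gamma_0}\le1-\frac c2 .
\]
Since $u<0$, it follows that
\[
r(u,v)=v+\int_{-v}^ur_u\,du'\ge v-\Big(1-\frac c2\Big)(u+v)\ge\frac c2\,v .
\]
Both assumptions have been improved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, points (2) and (3)]
Point (2) follows from Lemma \ref{ext} and the bound below $\Sigma$.

For point (3), let $u_0=-3R|t_0|$. The cone $u=u_0$ lies in the Schwarzschild part of $\cM_0$ and is complete. Consider the ingoing null geodesic that starts at $(u_0,v)$, with an affine parameter $\varsigma$ such that $dr/d\varsigma=-1$ initially. By the first equation in \eqref{g1}, $r$ is a concave function of $\varsigma$, so $dr/d\varsigma\le-1$ throughout. The affine length is thus at most the total decrease of $r$. The geodesic stays in $\{u<0\}$, where $-r_u\le1$. Hence its affine length is at most $|u_0|=3R|t_0|$, for every $v$.
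\end{proof}

\end{document}
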